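\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Mixing for the Cubic Schr\"odinger Equation]{Mixing Properties of the Gibbs Measure for the Cubic Schr\"odinger Equation on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55; Secondary 37A25, 37K10, 34L40}
\keywords{Gibbs measure, mixing, Riccati representation, ZS--AKNS system}

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger flow on the line is mixing of all orders with respect to its Gibbs measure, at every temperature and chemical potential. Correlations of local observables decay at least like a power of time. The main step is a bound, subquadratic in time, on the domain of dependence of a nondecaying solution. We derive it from a Riccati representation for the ZS--AKNS system.
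\end{abstract}
\maketitle

\section{Introduction}

Our aim is to establish ergodicity and mixing for the equation
\begin{equation}\label{nls}
iu_t+u_{xx}=2|u|^2u,\qquad (t,x)\in\R^2,
\end{equation}
in thermal equilibrium. On a circle the Gibbs measure is invariant but not ergodic, since the mass is a nonconstant conserved quantity. On the line the mass is almost surely infinite and this obstruction disappears. Bourgain \cite{B00} constructed the equilibrium dynamics on the line in 2000. To our knowledge, its ergodicity has remained open since then.

A sample of the Gibbs measure does not decay, so it has no scattering data. In their place we adapt the Riccati representation of Hryniv, Mykytyuk, and Perry \cite{HMP}, which builds on \cite{KPST}. Those authors describe a Schr\"odinger potential by two extremal solutions of a Riccati equation, each used on its own half-line, together with the gap between them. We use the corresponding triple for the ZS--AKNS system at complex values of the spectral parameter. It diagonalizes the time evolution, and it is almost insensitive to distant changes of the potential.

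We first define the measure. Fix $\beta>0$ and $m\in\R$. On $L^2(\C)$ let
\[
\mathcal H=-\frac1{4\beta}\Delta+\mathcal V,\qquad \mathcal V(z)=\beta(|z|^4+m|z|^2)-e_0,
\]
where $e_0$ is chosen to make the lowest eigenvalue zero. Let $\Omega>0$ be the normalized ground state. The \emph{Gibbs measure} $\mu$ is the probability measure on $C(\R;\C)$ whose restriction to each interval $[a,b]$ is
\begin{equation}\label{gibbs}
\Omega(w(a))\,\Omega(w(b))\exp\Bigl(-\int_a^b\mathcal V(w(x))\,dx\Bigr)\,\mathcal W(dw).
\end{equation}
Here $\mathcal W$ is Wiener measure with generator $\Delta/4\beta$ and with Lebesgue measure as initial distribution. Formally, $\mu$ has density $\exp(-\beta\int(|w'|^2+|w|^4+m|w|^2))$.

By a \emph{solution} we mean a continuous function on $\R^2$ that satisfies \eqref{nls} in distributions. Fix $0<\alpha\le1$ and set
\[
\|w\|_{\alpha,L}=\sup_{|x|\le L}|w(x)|+
\sup_{\substack{|x|,|x'|\le L\\0<|x-x'|\le1}}\frac{|w(x)-w(x')|}{|x-x'|^\alpha}.
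\]
A solution is \emph{tempered} if $\sup_{|t|\le T}\|u(t)\|_{\alpha,L}=O(L^\varepsilon)$ as $L\to\infty$, for all $T,\varepsilon>0$. Our first result is deterministic.

\begin{theorem}\label{thm:cone}
Let $T,K\ge1$, $N\ge3$, and $L=20TN$. Let $u_1,u_2$ be tempered solutions with $u_1(0)=u_2(0)$ on $[-L,L]$ and $\|u_j(t)\|_{\alpha,L}\le K$ for $0\le t\le T$. Set
\[
\delta=K^4\,\frac{TN^{-\alpha/2}+\log N}{N}.
\]
Then for each $t\in[0,T]$ there is $\theta\in\R$ such that
\[
|u_1(t,x)-e^{i\theta}u_2(t,x)|\le CK^2(1+|x|)\,\delta^{\alpha/2},\qquad |x|\le N,
\]
where $C$ depends only on $\alpha$.
\end{theorem}

The number $\delta$ is already small when $N=T^{1-c}$ for a small $c>0$. Up to a phase and a small error, the solution near the origin at time $T$ is therefore determined by the data on an interval of length $O(T^{2-c})$.

Theorem \ref{thm:cone} implies that a tempered solution is determined by its initial value (Corollary \ref{cor:unique}). Now take $\alpha=1/5$. Let $\Sigma$ be the set of initial values of tempered solutions, and define $\Phi_t:\Sigma\to\Sigma$ by $\Phi_tu(0)=u(t)$. Then $\mu(\Sigma)=1$ and $\Phi_t$ preserves $\mu$. Moreover, every random solution with law $\mu$ at each time is given by this flow (Lemma \ref{lem:flow}).

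Write $\Ex$ for integration against $\mu$, and let $\tau_aw=w(\cdot+a)$. For $R\ge1$, let $\mathcal L_R$ be the set of functions $f$ on $C(\R;\C)$ with
\[
|f|\le1,\qquad |f(w)-f(\tilde w)|\le\sup_{|x|\le R}|w(x)-\tilde w(x)|.
\]

\begin{theorem}\label{thm:main}
For all $\beta>0$ and $m\in\R$ the following hold.

\textup{(i)} The flow $\Phi_t$ is mixing of all orders: for $f_0,\dots,f_n\in L^\infty(\mu)$,
\[
\Ex\prod_{j=0}^nf_j\circ\Phi_{t_j}\longrightarrow\prod_{j=0}^n\Ex f_j
\qquad\text{as }\min_{i\ne j}|t_i-t_j|\to\infty.
\]

\textup{(ii)} There is an absolute constant $\gamma>0$ such that, for $f,g\in\mathcal L_R$,
\[
\sup_{x\in\R}\bigl|\Ex[(g\circ\tau_x)(f\circ\Phi_t)]-\Ex g\,\Ex f\bigr|
\le C(\beta,m,R)(1+|t|)^{-\gamma}.
\]
\end{theorem}

In particular, every measurable conserved quantity is almost surely constant, and every initial law that is absolutely continuous with respect to $\mu$ converges weakly to $\mu$. We will also deduce that the equilibrium solution satisfies
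\begin{equation}\label{twopoint}
\sup_x\bigl|\Ex\,u(t,0)\overline{u(0,x)}\bigr|\le C(1+|t|)^{-\gamma/2}.
\end{equation}
The proof gives $\gamma=1/12000$, which we do not expect to be close to optimal.

Gibbs measures for nonlinear Schr\"odinger equations were introduced by Lebowitz, Rose, and Speer \cite{LRS}. Invariance on the circle is due to Bourgain \cite{B94} and McKean \cite{McK4}. Bringmann and Staffilani \cite{BS} extended the construction of \cite{B00} on the line to higher powers. For deterministic constructions with nondecaying data, see \cite{Kl,KWXZ}. The arguments of \cite{B00,BS} compare two solutions by Gronwall's inequality, with a loss that is at least exponential in time.

Ergodicity in infinite volume is classical for hard rods \cite{AGL} and harmonic systems \cite{LL}. McKean and Vaninsky \cite{MV} conjectured it for nonlinear wave equations on the line. The closest earlier result we know is that of McKean \cite{McK3}, who proved it for the sinh-Gordon equation. That equation has finite propagation speed, which \eqref{nls} lacks. Aggarwal \cite{Agg} has determined the quasiparticle velocities of the Toda lattice in equilibrium.

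Our passage from Theorem \ref{thm:cone} to Theorem \ref{thm:main} adapts the shearing argument of Marcus \cite{Mar} for horocycle flows. A Galilean boost of size $a/T$ translates the solution by $a$ at time $T$. If the boost is applied only on $[-L,L]$, it changes $\mu$ by $O(|a|L^{1/2}/T)$ in total variation, as in arguments of Mermin--Wagner type \cite{MW}. This explains why we need $L=o(T^2)$. The use of spectral conservation laws for rough solutions follows \cite{HKV}, and also \cite{KMV}, where white noise is shown to be invariant for KdV on the line.

Section 2 constructs the Lax pair for continuous solutions and estimates the Riccati solutions. Section 3 bounds the quotient of two fundamental matrices on a large disc. Section 4 recovers the potentials from that bound and proves Theorem \ref{thm:cone}. Theorem \ref{thm:main} is proved in section 5, using facts about $\mu$ collected in the appendix.

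\section{Riccati Solutions and the ZS--AKNS System}

In sections 2--4, constants $C$ depend at most on $\alpha$. Matrix norms are operator norms, and we write $k=\xi+iy$. Set
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Q=\begin{pmatrix}0&u\\\bar u&0\end{pmatrix}.
\]
The Lax pair of \eqref{nls}, due to Zakharov and Shabat \cite{ZS}, is
\[
U=ik\sigma_3+Q,\qquad V=-2kU+i\sigma_3(Q_x-|u|^2).
\]
For smooth $u$, the matrix $Z=U_t-V_x+[U,V]$ is off-diagonal. Its entries are $u_t-i(u_{xx}-2|u|^2u)$ and the complex conjugate of this expression. If $\psi_x=U\psi$ and $\psi_1\ne0$, then $s=\psi_2/\psi_1$ solves the Riccati equation
\begin{equation}\label{ric}
s'=-2iks+\bar u-us^2.
\end{equation}

Our solutions need not be differentiable, so we first give a meaning to the equation $\Psi_t=V\Psi$.

\begin{proposition}\label{prop:lax}
For every solution $u$ there is a continuous matrix function $\Psi(t,x,k)$, entire in $k$, such that
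\[
\Psi_x=U\Psi,\quad \Psi(0,0,k)=I,\quad \det\Psi=1,\quad
\Psi(t,x,\bar k)=\sigma_1\overline{\Psi(t,x,k)}\sigma_1,
\]
and the following hold.

\textup{(a)} Let $P(t,x,k)=\Psi(t,x,k)\Psi(0,x,k)^{-1}$. If $\rho\ge1$ and $|k|+|u|\le\rho$ on $[-T,T]\times[x_0-1,x_0+1]$, then $\|P(t,x_0,k)\|\le3e^{C\rho^2T}$ for $|t|\le T$.

\textup{(b)} Let $\psi=\Psi c$ with $c\in\C^2$. Suppose $\psi_1$ never vanishes, and let $s=\psi_2/\psi_1$. For real $\phi\in C_c^\infty(\R)$ with $\int\phi=1$,
\begin{equation}\label{current}
\frac d{dt}\int\phi\log|\psi_1|\,dx
=4\xi y+\int\phi\,\Re(iu^2s^2-4kus)\,dx+\int\phi'\,\Im(us)\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Mollify $u$ in $(t,x)$ at scale $\varepsilon$, and form $Q,U,V,Z$ from the mollified function. Since $u$ is continuous and solves \eqref{nls}, $Z\to0$ locally uniformly as $\varepsilon\to0$. Define $\Psi$ by solving $\Psi_t=V\Psi$ along $x=0$ with $\Psi(0,0)=I$, and then solving $\Psi_x=U\Psi$.

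The transfer matrices $Y(t;x,x')=\Psi(t,x)\Psi(t,x')^{-1}$ depend only on $U$, so they converge locally uniformly. The matrix $D=\Psi_t-V\Psi$ vanishes at $x=0$ and satisfies $D_x=UD+Z\Psi$. Hence $D=\mathcal R\Psi$, where
\[
\mathcal R(t,x)=\int_0^xY(t;x,x')Z(t,x')Y(t;x',x)\,dx'
\]
tends to zero locally uniformly. Since $Q_x\Psi=(Q\Psi)_x-QU\Psi$, we obtain
\[
\Psi_t=(W+\mathcal R)\Psi+i\sigma_3(Q\Psi)_x,\qquad W=-2kU-i\sigma_3(|u|^2+QU).
\]

With $x_0,T,\rho$ as in (a), choose a smooth $\chi\ge0$ of integral one, supported in $|x-x_0|\le1/(4\rho)$, with $\|\chi'\|_{L^1}\le C\rho$. Set
\[
A(t)=\int\chi\, Y(t;x,x_0)\,dx,\qquad
B(t)=\int\bigl(\chi(W+\mathcal R)-i\chi'\sigma_3Q\bigr)Y(t;x,x_0)\,dx.
\]
Then $\|A-I\|\le e^{1/4}-1<1/2$, and $X(t)=\int\chi\Psi\,dx=A(t)\Psi(t,x_0)$ solves
\[
X'=BA^{-1}X.
\]
Both $A$ and $B$ converge uniformly as $\varepsilon\to0$. For $x_0=0$ we have $X(0)=A(0)$, and it follows that $\Psi$ converges locally uniformly in $(t,x,k)$. The determinant and symmetry relations hold because $U$ and $V$ are traceless and have the same symmetry. In the limit $\|B\|\le C\rho^2$, so Gronwall's inequality gives (a).

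For the mollified function, \eqref{ric} gives
\begin{align*}
\partial_t\psi_1/\psi_1&=-2ik^2-i|u|^2+(iu_x-2ku)s+\mathcal R_{11}+\mathcal R_{12}s\\
&=-2ik^2-2i|u|^2-4kus+iu^2s^2+i(us)_x+\mathcal R_{11}+\mathcal R_{12}s
\end{align*}
on any given compact set, once $\varepsilon$ is small. Take real parts, integrate against $\phi$ and over a time interval, and let $\varepsilon\to0$. This proves (b).
\end{proof}

We next recall the Weyl solutions. Fix $t$ and let $y>0$. If $\psi_x=U\psi$, then $J=|\psi_1|^2-|\psi_2|^2$ satisfies
\begin{equation}\label{J}
J'=-2y|\psi|^2\le-2yJ.
\end{equation}
A solution with $|\psi(0)|=1$ and $\psi_2(n)=0$ thus has $2y\int_0^n|\psi|^2\le1$. Letting $n\to\infty$ along a subsequence, we obtain a nonzero solution $\psi^+\in L^2(0,\infty)$. It is unique up to a factor, since the Wronskian of two such solutions is constant and integrable. For this solution $J(x)=2y\int_x^\infty|\psi^+|^2$, which is positive and, by \eqref{J}, decays exponentially.

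The substitution $\psi(x)\mapsto\sigma_1\psi(-x)$ replaces $u(x)$ by $-\bar u(-x)$ and produces a solution $\psi^-\in L^2(-\infty,0)$. We define
\[
s_+=\frac{\psi_2^+}{\psi_1^+},\qquad s_-=\frac{\psi_1^-}{\psi_2^-},\qquad
G=\begin{pmatrix}1&s_-\\s_+&1\end{pmatrix},\qquad v=\det G=1-s_+s_-.
\]
Then $|s_\pm|<1$. The value $s_+(x)$ depends only on the potential to the right of $x$, and $s_-(x)$ only on the potential to the left. The triple $(s_-,s_+,v)$ is our Riccati representation.

Suppose now that $u$ is tempered. Proposition \ref{prop:lax}(a) gives $\|P(t,x,k)\|\le e^{o(|x|)}$ for fixed $t$ and $k$. Therefore $\psi^\pm(t,x)=P(t,x)\psi^\pm(0,x)$ are Weyl solutions at time $t$. This diagonalizes $P$:
\begin{equation}\label{diag}
P(t,x)=G(t,x)\begin{pmatrix}d_+&0\\0&d_-\end{pmatrix}G(0,x)^{-1},\qquad
d_+=\frac{\psi_1^+(t,x)}{\psi_1^+(0,x)},\quad d_+d_-=\frac{v(0,x)}{v(t,x)}.
\end{equation}

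The following estimates concern a fixed time.

\begin{proposition}\label{prop:ric}
Let $\|u\|_{\alpha,L}\le K$ with $K,L\ge1$. Let $y>0$ and $\kappa=1+K/y$.

\textup{(a)} For $|x|\le L-1$ we have $1/(4\kappa)\le|v|\le2$, $\|G\|\le2$, and $\|G^{-1}\|\le8\kappa$.

\textup{(b)} If $x\le L-1$ and $s,\tilde s$ solve \eqref{ric} on $[x,L]$ with $|s|,|\tilde s|\le1$, then
\[
|s(x)-\tilde s(x)|\le4\kappa e^{-2y(L-1-x)}.
\]

\textup{(c)} If $|k|=N\ge16K^2$ and $|x|\le L-N-1$, then $|2iks_+(x)-\bar u(x)|\le\omega(y)$, where
\[
\omega(y)=\begin{cases}3N,&y<8KN^{-\alpha/2},\\ CKN^{1-\alpha}/y,&y\ge8KN^{-\alpha/2}.\end{cases}
\]
\end{proposition}

\begin{proof}
Let $s$ solve \eqref{ric} with $|s|\le1$ on $[x,x+1]\subset[-L,L]$. The function $p=1-|s|^2\ge0$ satisfies
\[
p'=-4y+(4y-2\Re(us))p\le-4y+(4y+2K)p.
\]
Integration over $[x,x+1]$ yields
\begin{equation}\label{gap}
1-|s(x)|^2\ge\frac{4y}{4y+2K}(1-e^{-2})\ge\frac1{2\kappa}.
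\end{equation}
Since $|v|\ge1-|s_+|$, this proves (a).

For (b), let $\psi=\psi_1(1,s)^T$ solve $\psi'=U\psi$ with $\psi_1(x)=1$, and define $\tilde\psi$ in the same way. By \eqref{J} and \eqref{gap},
\[
|\psi_1(L-1)|^2,\ |\tilde\psi_1(L-1)|^2\le2\kappa e^{-2y(L-1-x)}.
\]
The Wronskian $\psi_1\tilde\psi_1(\tilde s-s)$ is constant, and (b) follows.

In (c), the first case follows from $|s_+|<1$. Assume then that $y\ge8KN^{-\alpha/2}$. On $[-L+1,L]$, the average $q(x)=N\int_{x-1/N}^x\bar u$ satisfies
\[
|q|\le K,\qquad |q-\bar u|\le KN^{-\alpha},\qquad |q'|\le KN^{1-\alpha}.
\]
Solve \eqref{ric} backward from $\tilde s(L)=q(L)/(2ik)$, and let $r=\tilde s-q/(2ik)$. Then
\[
r'=-2ikr+(\bar u-q)-\frac{q'}{2ik}-u\tilde s^2,\qquad r(L)=0.
\]
As long as $|\tilde s|\le\frac12N^{-\alpha/2}$ on $[x,L]$, Duhamel's formula gives
\[
|r(x)|\le KN^{-\alpha}/y\le\tfrac18N^{-\alpha/2}.
\]
Since also $K/(2N)\le\frac18N^{-\alpha/2}$, we get $|\tilde s(x)|\le\frac14N^{-\alpha/2}$. By continuity, these bounds hold on all of $[-L+1,L]$. Hence $|2ik\tilde s-\bar u|\le3KN^{1-\alpha}/y$.

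Finally, $y\kappa\le2N$ and $yN\ge8\sqrt N$. By (b),
\[
2N|s_+(x)-\tilde s(x)|\le8N\kappa e^{-2yN}\le16N^2e^{-16\sqrt N}/y\le C/y.\qedhere
\]
\end{proof}

\section{The Direct Problem}

We now assume the hypotheses of Theorem \ref{thm:cone}. Let $\Psi_1,\Psi_2$ be the fundamental matrices of $u_1,u_2$, and set
\[
E(t,x,k)=\Psi_1(t,x,k)\Psi_2(t,x,k)^{-1}.
\]
This matrix is entire in $k$. On the circle $|k|=N$, each of its two factors can be as large as $e^{cTN^2}$. The next result shows that almost all of this growth cancels.

\begin{proposition}\label{prop:direct}
Suppose $N\ge16K^2$. There is $C_1=C_1(\alpha)\ge1$ such that
\[
\log\|E(t,x,k)\|\le\Lambda:=C_1K^3(TN^{-\alpha/2}+\log N)
\]
for $0\le t\le T$, $|x|\le L/2$, and $|k|\le N/2$.
\end{proposition}

\begin{proof}
First let $|k|=N$ and $y>0$. We estimate $d_+$ in \eqref{diag} for either solution. Since $|x|+1\le L-N-1$, Proposition \ref{prop:ric}(c) applies on $[x-1,x+1]$. The product $u\bar u$ is real, so on that interval
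\[
|\Re(4kus_+)|=\bigl|\Re\bigl(2iu(2iks_+-\bar u)\bigr)\bigr|\le2K\omega,
\qquad |s_+|\le\frac{K+\omega}{2N}.
\]
Apply \eqref{current} with a fixed bump function translated to $[x-1,x+1]$. Because $\partial_x\log|\psi_1^+|=-y+\Re(us_+)$, the increment of $\int\phi\log|\psi_1^+|$ over $[0,t]$ differs from $\log|d_+|$ by $O(K)$. Thus
\[
\bigl|\log|d_+|-4\xi yt\bigr|\le h(y):=C\bigl(K+TK\omega(y)+TK^3/N\bigr).
\]
By \eqref{diag} and Proposition \ref{prop:ric}(a), we also have $|d_+d_-|^{\pm1}\le8\kappa$. The diagonal matrices $D_1,D_2$ in \eqref{diag} therefore satisfy
\begin{equation}\label{D}
\|D_1D_2^{-1}\|\le C\kappa^2e^{2h},\qquad
\|D_1\|\,\|D_2^{-1}\|\le C\kappa^2e^{2h+8yNT}.
\end{equation}

The initial values agree on $[-L,L]$, so $\Psi_1(0,x)=\Psi_2(0,x)$. Consequently
\[
E=P_1P_2^{-1}=G_1(t,x)D_1\Gamma D_2^{-1}G_2(t,x)^{-1},\qquad
\Gamma=G_1(0,x)^{-1}G_2(0,x).
\]
Proposition \ref{prop:ric}(a),(b), together with the mirror image of (b) for $s_-$, gives
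\[
\|\Gamma-I\|\le32\kappa^2e^{-2y(L/2-1)}\le32\kappa^2e^{-8yNT}.
\]
Writing $\Gamma=I+(\Gamma-I)$ and using \eqref{D}, we obtain
\begin{equation}\label{circle}
\|E\|\le C\kappa^5e^{2h(y)}.
\end{equation}

We now average over the semicircle, where $y=N\sin\vartheta$. Since $K\le N$, we have $\int_0^\pi\log\kappa\,d\vartheta\le C$. Also,
\[
\int_0^\pi\omega(N\sin\vartheta)\,d\vartheta
\le C\bigl(KN^{-\alpha/2}+KN^{-\alpha}\log N\bigr)\le CKN^{-\alpha/2}.
\]
By \eqref{circle} and the symmetry $k\mapsto\bar k$, the mean of $\log\|E\|$ over $|k|=N$ is at most $CK^3(1+TN^{-\alpha/2})$. The function $\log\|E\|$ is subharmonic, and it is nonnegative because $\det E=1$. By the Poisson inequality, its values on $|k|\le N/2$ are at most three times this mean.
\end{proof}

\section{The Inverse Problem}

Here we fix $t\in[0,T]$ and recover the relation between $u_1(t)$ and $u_2(t)$ from Proposition \ref{prop:direct}. Note that $K\Lambda/N=C_1\delta$. Theorem \ref{thm:cone} is trivial when $\delta$ is bounded below, since $|u_j|\le K$. We may therefore assume
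\begin{equation}\label{small}
K\Lambda/N\le1/720.
\end{equation}
This implies $N\ge16K^2$, so the proposition applies.

We use two further properties of $E$. First, $E_x=U_1E-EU_2$, and in particular
\begin{equation}\label{E12}
\partial_xE_{12}=2ikE_{12}+u_1E_{22}-u_2E_{11}.
\end{equation}
Second, for real $k$ we have $E_{22}=\overline{E_{11}}$, $E_{21}=\overline{E_{12}}$, and $\det E=1$. Hence
\begin{equation}\label{su}
\|E\|=|E_{11}|+|E_{12}|\le1+2|E_{12}|,\qquad k\in\R.
\end{equation}
Away from the real axis, \eqref{E12} makes $E_{12}$ small relative to $E$. On the real axis, \eqref{su} bounds $E$ by $E_{12}$. We combine the two by the maximum principle.

Fix $|x_0|\le N+1$ and consider $|x-x_0|\le\Lambda+1$. Such $x$ satisfy $|x|\le L/2$. On the rectangle $|\xi|\le N/3$, $|y|\le N/6$, which lies in $|k|\le N/2$, define
\[
F(x,k)=E(t,x,k)\exp(-24\Lambda k^2/N^2).
\]
Then $\|F\|\le e^{-\Lambda}\le1/N$ on the vertical sides, and $\|F\|\le e^{2\Lambda}$ on the horizontal sides. Set $y_0=N/(12\Lambda)$ and
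\[
S=\max\bigl\{e^{-|x-x_0|}\|F(x,\xi)\|:\ |x-x_0|\le\Lambda+1,\ -N/3\le\xi\le N/3\bigr\}.
\]
We have $S\ge\|E(t,x_0,0)\|\ge1$. Apply the maximum principle to $\log\|F\|-|y|/y_0$ in the upper and lower halves of the rectangle. This gives
\begin{equation}\label{F}
\|F(x,k)\|\le Se^{|x-x_0|+|y|/y_0}.
\end{equation}

Let $|x-x_0|\le\Lambda$. The entries of $F$ also satisfy \eqref{E12}. Integrate that equation from $x-1$ to $x$ when $y=y_0$, and from $x+1$ to $x$ when $y=-y_0$. In both cases \eqref{F} yields
\begin{equation}\label{F12}
|F_{12}(x,k)|\le e^2Se^{|x-x_0|}\Bigl(e^{-2y_0}+\frac K{y_0}\Bigr)
\le\frac{15K}{y_0}Se^{|x-x_0|}.
\end{equation}
The last bound also holds on the vertical sides, where $\|F\|\le1/N$. By the maximum principle, it holds for real $k$ with $|k|\le N/3$.

For $|x-x_0|\ge\Lambda$ we have $e^{-|x-x_0|}\|F(x,\xi)\|\le1$ directly from Proposition \ref{prop:direct}. Together with \eqref{su} and \eqref{small}, this gives
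\[
S\le1+\frac{30K}{y_0}S\le1+\frac S2.
\]
Thus $S\le2$. Evaluating \eqref{F12} at $x=x_0$ and $k=0$, we have proved:

\begin{proposition}\label{prop:inverse}
Under \eqref{small}, for $|x|\le N+1$,
\[
|E_{12}(t,x,0)|\le\delta_1:=360C_1\delta\le1/2.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $a=E_{11}(t,\cdot,0)$ and $b=E_{12}(t,\cdot,0)$. Then
\[
a'=u_1\bar b-\bar u_2b,\qquad b'=u_1\bar a-u_2a.
\]
For $|x|\le N+1$ we have $|b|\le\delta_1$, $1\le|a|\le2$, and $|a'|\le2K\delta_1$. So $b'$ is $\alpha$-H\"older with constant $CK^2$ on intervals of length one. Comparing $b'(x)$ with its average over $[x,x+\delta_1^{1/2}]$ gives
\[
|u_1-(a/\bar a)u_2|\le|b'|\le2\delta_1^{1/2}+CK^2\delta_1^{\alpha/2},\qquad |x|\le N.
\]
Since $|(a/\bar a)'|\le4K\delta_1$, the theorem follows with $e^{i\theta}=a(0)/\overline{a(0)}$.
\end{proof}

\begin{corollary}\label{cor:unique}
Two tempered solutions with the same initial value coincide.
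\end{corollary}

\begin{proof}
Fix $T$ and let $N\to\infty$ in Theorem \ref{thm:cone}, with $K=O(N^\varepsilon)$. Passing to a convergent subsequence of phases, we find $u_1(t)=e^{i\theta(t)}u_2(t)$ for each $t\ge0$. The symmetry $u(t)\mapsto\overline{u(-t)}$ covers $t<0$.

If $u_2(t_0)\equiv0$ for some $t_0$, the same comparison with the zero solution gives $u_2\equiv0$, and hence $u_1\equiv0$. Otherwise, given $t_0$, choose a test function $\phi$ with $\int\phi u_2(t_0)\ne0$. By \eqref{nls}, the functions $c_j(t)=\int\phi u_j(t)$ are $C^1$ and satisfy both $c_1=e^{i\theta}c_2$ and $c_1'=e^{i\theta}c_2'$. Thus $e^{i\theta}=c_1/c_2$ is constant near $t_0$. It equals one at $t=0$, and therefore for all $t$.
\end{proof}

\section{Proof of the Main Theorem}

From now on $\alpha=1/5$ and $\eta=10^{-3}$, and constants may depend on $\beta$ and $m$. We say that $f$ has \emph{charge} $l\in\mathbb Z$ if $f(e^{i\theta}w)=e^{il\theta}f(w)$, and that $f$ is \emph{neutral} if $l=0$. If $l\ne0$, then $\Ex f=0$.

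\begin{proposition}\label{prop:shear}
Let $T\ge4$, $R\le T^\eta$, $|a|\le T^\eta$, $x_0\in\R$, and $t_1,\dots,t_n\in[0,T]$. Let $g\in\mathcal L_R$, and let $f_1,\dots,f_n\in\mathcal L_R$ be neutral. Set
\[
X_a=(g\circ\tau_{x_0})\prod_{j=1}^nf_j\circ\tau_{at_j/T}\circ\Phi_{t_j}.
\]
Then $|\Ex X_a-\Ex X_0|\le C_nT^{-\eta}$.
\end{proposition}

\begin{proof}
Take $N=T^{19/20}$, $L=20TN$, $K=T^\eta$, and $\nu=-a/(2T)$. Then $\delta\le CT^{-41\eta}$ and $|\nu|L^{1/2}\le CT^{-24\eta}$.

Let $\varphi$ be the Lipschitz function with $\varphi'=\nu\mathbf 1_{[-L,L]}$ and $\varphi(x_0)=0$. For $w$ distributed according to $\mu$, put $\tilde w=e^{i\varphi}w$. By Lemma \ref{lem:twist}, the law of $\tilde w$ is absolutely continuous with respect to $\mu$ and within $CT^{-\eta}$ of it in total variation. Hence $\tilde w\in\Sigma$ almost surely, and
\begin{equation}\label{tv}
|\Ex X_0(\tilde w)-\Ex X_0(w)|\le CT^{-\eta}.
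\end{equation}

By Galilean invariance, both
\[
u_1(t)=\Phi_t\tilde w\qquad\text{and}\qquad
u_2(t,x)=e^{i(\varphi(0)+\nu x-\nu^2t)}(\Phi_tw)(x-2\nu t)
\]
are tempered solutions. Their initial values agree on $[-L,L]$. Consider the event on which $\|u_j(t)\|_{\alpha,L}\le K$ for $j=1,2$ and $0\le t\le T$, and $|w|\le K$ on $[x_0-R,x_0+R]$. We have $\|u_2(t)\|_{\alpha,L}\le2\|\Phi_tw\|_{\alpha,2L}$. So \eqref{tail} with large $p$, together with the total variation bound, shows that this event has probability at least $1-CT^{-\eta}$.

On this event, Theorem \ref{thm:cone} and neutrality give
\[
|f_j(u_1(t_j))-f_j(u_2(t_j))|\le CK^2R\,\delta^{1/10}\le CT^{-\eta}.
\]
On $[-R,R]$, the function $u_2(t_j)$ differs by at most $|\nu|RK\le T^{-\eta}$ from a constant unimodular multiple of $\tau_{at_j/T}\Phi_{t_j}w$. Likewise, $|\tilde w-w|\le|\nu|RK$ on $[x_0-R,x_0+R]$. Hence $|X_0(\tilde w)-X_a(w)|\le C_nT^{-\eta}$ on the event, and \eqref{tv} completes the proof.
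\end{proof}

For $f\in\mathcal L_R$, write $f_{a,b}=(f\circ\tau_a)\overline{(f\circ\tau_b)}$. If $0\le a,b\le A$, then $\frac12f_{a,b}\in\mathcal L_{R+A}$. If $f$ has a charge, then $f_{a,b}$ is neutral. The spatial mixing estimate \eqref{space} implies
\begin{equation}\label{avg}
\frac1{A^2}\int_0^A\!\!\int_0^A\bigl|\Ex f_{a,b}-|\Ex f|^2\bigr|\,da\,db\le\frac{CR}A.
\end{equation}
Translation invariance and the Cauchy--Schwarz inequality give, for any bounded $X$,
\begin{equation}\label{vdc}
|\Ex X|^2\le\frac1{A^2}\int_0^A\!\!\int_0^A
\Ex\bigl[(X\circ\tau_a)\overline{(X\circ\tau_b)}\bigr]\,da\,db.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(ii)}]
By invariance we may exchange $f$ and $g$, so it suffices to treat $t=T\ge4$. Let $X=(g\circ\tau_x)(f\circ\Phi_T)$.

Suppose first that $f$ is neutral. Apply Proposition \ref{prop:shear} with $n=1$ and $t_1=T$, and average over $0\le a\le T^\eta$. By \eqref{avg}, the average of $f\circ\tau_a$ is within $CR^{1/2}T^{-\eta/2}$ of $\Ex f$ in $L^2(\mu)$. Since $\Phi_T$ preserves $\mu$,
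\begin{equation}\label{neutral}
|\Ex X-\Ex g\,\Ex f|\le CR^{1/2}T^{-\eta/2}.
\end{equation}
This bound is trivial for $R>T^\eta$, so it holds for all $R\ge1$.

Next suppose that $f$ has nonzero charge. The flow commutes with translations, so the integrand in \eqref{vdc} equals $\Ex[(g_{a,b}\circ\tau_x)(f_{a,b}\circ\Phi_T)]$. By \eqref{neutral} and \eqref{avg},
\[
|\Ex X|^2\le CR/A+C(R+A)^{1/2}T^{-\eta/2}.
\]
With $A=T^{\eta/3}$ we get $|\Ex X|\le C_RT^{-\eta/6}$, uniformly in the charge.

For general $f\in\mathcal L_R$, the function
\[
f^{(l)}(w)=\frac1{2\pi}\int_0^{2\pi}f(e^{i\theta}w)e^{-il\theta}\,d\theta
\]
lies in $\mathcal L_R$ and has charge $l$. These functions give an orthogonal decomposition of $f$ in $L^2(\mu)$. The map $\theta\mapsto f(e^{i\theta}w)$ has Lipschitz constant at most $\sup_{[-R,R]}|w|$, so Parseval's identity gives $\sum l^2\|f^{(l)}\|_{L^2}^2\le C_R$. Splitting the sum at $|l|=M$, we obtain
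\[
|\Ex X-\Ex g\,\Ex f|\le C_R(MT^{-\eta/6}+M^{-1}).
\]
The choice $M=T^{\eta/12}$ proves (ii) with $\gamma=\eta/12$.
\end{proof}

To obtain \eqref{twopoint}, take $f(w)=w(0)/\max(|w(0)|,\lambda)$ with $\lambda\ge1$, and $g=\bar f$. Then $f\in\mathcal L_1$, $\Ex f=0$, and $\|w(0)-\lambda f\|_{L^2}\le C\lambda^{-2}$ by \eqref{mom}. It remains to choose $\lambda=(1+|t|)^{\gamma/4}$.

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(i)}]
Bounded Lipschitz cylinder functions are dense in $L^p(\mu)$ for $p<\infty$, and their Fej\'er means in $\theta$ converge boundedly. By H\"older's inequality and invariance, we may therefore assume that every $f_j$ lies in $\mathcal L_R$ and has a charge.

First let all $f_j$ be neutral. We use induction on $n$, the case $n=0$ being trivial. Take a sequence of time tuples whose gaps tend to infinity. After passing to a subsequence, relabeling, and shifting time, we have $0=t_0<\dots<t_n=T$ and $t_j/T\to c_j$, with $c_n=1$. By the induction hypothesis we may subtract a constant from $f_n$ and assume $\Ex f_n=0$.

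Fix $A>0$. Apply Proposition \ref{prop:shear} with $g=f_0$ and $x_0=0$, and average over $a\in[0,A]$. Translations act continuously on $L^1(\mu)$, so we may replace $t_j/T$ by $c_j$. The Cauchy--Schwarz inequality then gives
\[
\limsup\Bigl|\Ex\prod_{j=0}^nf_j\circ\Phi_{t_j}\Bigr|^2
\le\limsup\frac1{A^2}\int_0^A\!\!\int_0^A
\Ex\prod_{j=1}^n(f_j)_{c_ja,c_jb}\circ\Phi_{t_j}\,da\,db.
\]
By the induction hypothesis, the integrand tends to $\prod_{j=1}^n\Ex(f_j)_{c_ja,c_jb}$. By dominated convergence and \eqref{avg} for $f_n$, the right side is at most $CR/A$. Letting $A\to\infty$ completes the neutral case.

Finally, suppose some $f_i$ has nonzero charge, so that $\prod\Ex f_j=0$. Apply \eqref{vdc} to $X=\prod f_j\circ\Phi_{t_j}$. By the neutral case, the integrand tends to $\prod_j\Ex(f_j)_{a,b}$. Using \eqref{avg} for $f_i$, we get $\limsup|\Ex X|^2\le CR/A$ for every $A$. Hence $\Ex X\to0$.
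\end{proof}

\appendix
\section{The Gibbs Measure as a Markov Process}

The operator $\mathcal H$ has discrete spectrum. Its ground state $\Omega$ is simple, radial, bounded, and exponentially decaying. By the Feynman--Kac formula, $\mu$ is the law of a stationary Markov process with semigroup $\Omega^{-1}e^{-x\mathcal H}\Omega$. It is invariant under $w\mapsto e^{i\theta}w$. The Markov property and the spectral gap give a constant $c>0$ such that
\begin{equation}\label{space}
\bigl|\Ex[(f\circ\tau_a)\bar f\,]-|\Ex f|^2\bigr|\le e^{-c(|a|-2R)_+},\qquad f\in\mathcal L_R.
\end{equation}
On $[0,1]$ the density in \eqref{gibbs} is at most $C\Omega(w(0))$. Hence, for every $p<\infty$,
\begin{equation}\label{mom}
\Bigl\|\sup_{[x,x+1]}|w|\Bigr\|_{L^p(\mu)}\le C_p,\qquad
\|w(x)-w(x')\|_{L^p(\mu)}\le C_p|x-x'|^{1/2}.
\end{equation}

\begin{lemma}\label{lem:twist}
Let $\varphi$ be real and Lipschitz, with $\varphi'=\nu\mathbf 1_{[-L,L]}$. The law of $e^{i\varphi}w$ has a density $\rho_\nu$ with respect to $\mu$, and $\Ex|\rho_\nu-1|\le C|\nu|L^{1/2}$.
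\end{lemma}

\begin{proof}
Under $\mathcal W$, the process $z=e^{i\varphi}w$ is a Brownian motion with the linear drift $i\varphi'z$. The density in \eqref{gibbs} depends only on $|w|$, so Girsanov's theorem gives
\[
\rho_\nu=e^{\nu A-\nu^2B},\qquad
A=2\beta\int_{-L}^L\Im(\bar w\,dw),\qquad B=\beta\int_{-L}^L|w|^2\,dx.
\]
We have $\rho_\nu^{1/2}=\rho_{\nu/2}e^{-\nu^2B/4}$, and $B$ is unchanged by $w\mapsto e^{i\varphi/2}w$. Therefore
\[
\Ex\rho_\nu^{1/2}=\Ex e^{-\nu^2B/4}\ge1-C\nu^2L.
\]
It follows that $\Ex|\rho_\nu-1|\le2\|\rho_\nu^{1/2}-1\|_{L^2}\le C|\nu|L^{1/2}$.
\end{proof}

The existence statement below goes back to \cite{B00}; see also \cite{BS}. We derive it from the periodic theory in the form that we use.

\begin{lemma}\label{lem:flow}
There is a random solution $u$ such that $u(t)$ has law $\mu$ for every $t$. Every such solution is almost surely tempered, with $\alpha=1/5$. The set $\Sigma$ is Borel and has full measure, and $\Phi_t$ is a Borel flow that preserves $\mu$ and commutes with translations. For $T,L\ge1$, $K>0$, and $p<\infty$,
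\begin{equation}\label{tail}
\mu\Bigl\{w:\sup_{|t|\le T}\|\Phi_tw\|_{\alpha,L}>K\Bigr\}\le C_pTLK^{-p}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be a random distributional solution whose laws at fixed times satisfy \eqref{mom}. Mollify in $x$ at scale $\varepsilon\le1$ and use \eqref{nls}. Minkowski's inequality gives
\[
\|u(t,x)-u(t',x)\|_{L^p}\le C_p\bigl(\varepsilon^{1/2}+|t-t'|\varepsilon^{-3/2}\bigr).
\]
For $|t-t'|\le1$ and $\varepsilon=|t-t'|^{1/2}$, the right side is $C_p|t-t'|^{1/4}$. By Kolmogorov's criterion, $u$ has a continuous version whose $C^{1/5}$ norm on any unit square has moments of all orders, bounded uniformly in the square. A union bound gives the estimate \eqref{tail} for $u$. The Borel--Cantelli lemma, applied along dyadic values of $L$, shows that $u$ is almost surely tempered.

For existence, let $\mu_\ell$ be the Gibbs measure on the circle of length $\ell$. The periodic problem has global distributional solutions, continuous in time with values in $L^2$, and its flow preserves $\mu_\ell$ \cite{B94,McK4}. On $[a,b]$, the density of $\mu_\ell$ with respect to $\mu$ is
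\[
\frac{e^{-(\ell-b+a)\mathcal H}(w(b),w(a))}
{\Omega(w(a))\,\Omega(w(b))\operatorname{tr}e^{-\ell\mathcal H}}.
\]
This tends to one uniformly as $\ell\to\infty$, because a Schr\"odinger operator with quartic potential is intrinsically ultracontractive \cite{DS}. The preceding moment bounds thus hold uniformly for large $\ell$, and the periodic solutions are tight in $C(\R^2;\C)$. Any limit in law solves \eqref{nls} and has law $\mu$ at each time.

The tempered solutions form a Borel subset of $C(\R^2;\C)$ that is invariant under translations in $t$ and $x$. On this set the continuous map $u\mapsto u(0)$ is injective, by Corollary \ref{cor:unique}. By the Lusin--Souslin theorem, its image $\Sigma$ and its inverse are Borel. The remaining assertions follow because $u(t)=\Phi_tu(0)$ almost surely.
\end{proof}

\end{document}
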